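# The one-sided Muckenhoupt problem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^+$ be the one-sided Hardy–Littlewood maximal operator on $\mathbb R^d$, and let $1<p<\infty$. We prove that the condition $w\in A_p^+$ characterizes the weighted weak type $(p,p)$ inequality for $M^+$ if and only if $d\le 3$. It characterizes the strong type inequality if and only if $d=1$. In every dimension it implies boundedness on $L^q(w)$ for all $q>p$. We also characterize the strong type weights in the plane, and for the parabolic forward-in-time maximal operator without time lag.

## 1. Introduction

### 1.1. The problem

The one-sided maximal operator on $\mathbb R^d$ is
$$M^+f(x)=\sup_{h>0}h^{-d}\int_{x+[0,h]^d}|f|.$$
A *weight* is a locally integrable function that is positive almost everywhere. Given a weight $w$ and $1<p<\infty$, put $\sigma=w^{1-p'}$. We write $w\in A_p^+$ if
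$$\sup_{z,h}\ h^{-dp}\,w(z-[0,h]^d)\,\sigma(z+[0,h]^d)^{p-1}<\infty .$$
This condition is necessary for the weak type bound $M^+:L^p(w)\to L^{p,\infty}(w)$, and hence for the strong type bound on $L^p(w)$. The problem is whether it is sufficient.

In the *parabolic version*, the two cubes are replaced by the lower and upper halves of a rectangle $Q\times(t-h^\kappa,t+h^\kappa)$, where $Q\subset\mathbb R^n$ is a cube of side $h$. This is the geometry of the doubly nonlinear equation
$$\partial_t(u^{\kappa-1})=\operatorname{div}(|\nabla u|^{\kappa-2}\nabla u).\tag{1.1}$$
Saari [11] studied parabolic BMO in this geometry, with a time lag separating the two halves. Kinnunen and Saari [5] built a weighted theory on his chaining arguments. They identified the lag as the main obstacle in the earlier approaches to the one-sided problem. They also named the strong type characterization, open even in the plane, among the most important questions of the subject.

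### 1.2. Previous results

* For $d=1$, Sawyer [13] proved that $A_p^+$ characterizes both the weak and the strong type.
* For $d=2$, Forzani, Martín-Reyes and Ombrosi [3] proved that it characterizes the weak type, also for pairs of weights.
* For dyadic or lagged substitutes of $M^+$, sufficiency was proved by Ombrosi [10] (weak type), and by Lerner and Ombrosi [8] and Berkovits [1] (strong type).
* In the parabolic setting, Kinnunen and Saari [5] characterized the weak and strong types for positive lag, and the weak type for zero lag. The theory with positive lag is developed further in [4, 6]. Cruz-Uribe and Myyryläinen [2] proved two-weight parabolic estimates, including a sufficient condition of Sawyer type.
* For $d\ge3$ and $p>1$, Wang [14] showed that the *two-weight* condition does not imply the weak type. He also reports that Ombrosi and Nazarov disproved, for $d=3$, both the weak $(1,1)$ Fefferman–Stein inequality and the weak $(1,1)$ inequality for $A_1^+$ weights.

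To my knowledge, the one-weight problem for $p>1$ remained open for the weak type in every dimension $d\ge3$, and for the strong type in every dimension $d\ge2$.

### 1.3. New results

Our first theorem decides all these cases.

**Theorem 1.** *Let $1<p<\infty$.*

*(a) If $d=3$, then $M^+:L^p(w)\to L^{p,\infty}(w)$ is bounded if and only if $w\in A_p^+$.*

*(b) If $d\ge4$, there is $w\in A_p^+$ for which the weak type $(p,p)$ inequality fails, even on indicator functions.*

*(c) If $d\ge2$, there is $w\in A_p^+$ such that $M^+$ is unbounded on $L^p(w)$ and $w\notin A_r^+$ for $1<r<p$. The same holds in the parabolic setting without lag, for all $n\ge1$ and $\kappa\ge1$.*

Part (a) holds although its two-weight and endpoint analogues are false. The next theorem shows that, for a given weight, the failures in (b) and (c) can occur at only one exponent. The two-weight condition is recalled in Section 2.

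**Theorem 2.** *Let $d\ge1$, $1\le p<q<\infty$ and $(u,v)\in A_p^+$. Then $M^+:L^q(v)\to L^q(u)$ is bounded. In particular, with $M^-$ the reflected operator, the Fefferman–Stein inequality*
$$\int (M^+f)^q\,u\le C_{d,q}\int|f|^q\,M^-u$$
*holds for every $d$ and every $1<q<\infty$.*

The third theorem characterizes the strong type in the plane.

**Theorem 3.** *Let $1<p<\infty$ and $d=2$. Then $M^+$ is bounded on $L^p(w)$ if and only if $\sigma$ is locally integrable and*
$$\int_{B}M^+(\sigma1_{B^+})^p\,w\le C\,\sigma(B^+)\tag{1.2}$$
*for every axis-parallel square $B$, where $B^+$ is its upper right quarter. The same holds in the parabolic setting without lag, for all $n\ge1$ and $\kappa\ge1$, with $B$ a parabolic rectangle and $B^+$ its upper half.*

The main tool is Theorem 8. It reduces bounds for $M^+$ to bounds for its restrictions to single layers, each at a fixed distance from the boundary of the orthant.

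This reduction explains the role of dimension three. It freezes the smallest coordinate of the displacement $y-x$, and the largest coordinate is fixed by the scale. In $\mathbb R^3$ one coordinate remains, and the linear order of $\mathbb R$ handles it. In $\mathbb R^4$ two remain, which leaves room for a counterexample.

We do not give an explicit description of the good weights at the critical exponent for the strong type when $d\ge3$, or for the weak type when $d\ge4$.

## 2. Notation and two covering lemmas

We treat both geometries on $\mathbb R^d$ together. In the parabolic case $d=n+1$, $\kappa\ge1$ and $y=(\xi,t)\in\mathbb R^n\times\mathbb R$. In the orthant case we put $\kappa=1$.

| | orthant case | parabolic case |
|---|---|---|
| $\lVert y\rVert$ | $\max_i\lvert y_i\rvert$ | $\max\{2\lvert\xi\rvert_\infty,\lvert t\rvert^{1/\kappa}\}$ |
| cone $\Gamma$ | $[0,\infty)^d$ | $\{t\ge0\}$ |
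| depth $\rho(y)$ | $(\min_i y_i)_+$ | $t_+^{1/\kappa}$ |
| direction $\mathbf e$ | $(1,\dots,1)$ | $(0,1)$ |

Put $D=d-1+\kappa$ and $\mathbf e_r=r^\kappa\mathbf e$, so that $\|\mathbf e_r\|=\rho(\mathbf e_r)=r$. Write $x\preceq y$ if $y-x\in\Gamma$. For sets, $U\preceq V$ means that $x\preceq y$ for all $x\in U$ and $y\in V$.

Distances refer to the metric $\|x-y\|$. The function $\rho$ is 1-Lipschitz and nondecreasing with respect to $\preceq$. It satisfies $\rho(y)\le\|y\|$ and is positive exactly on the interior of $\Gamma$.

The closed ball $B(z,h)$ has measure proportional to $h^D$. The sets $B^\pm(z,h)=B(z,h)\cap(z\pm\Gamma)$ have measure $h^D$. In both geometries
$$M^+f(x)=\sup_{h>0}h^{-D}\int_{B^+(x,h)}|f|.$$
From now on all functions $f$ are nonnegative. By monotone convergence, it suffices to prove norm inequalities for bounded $f$ with compact support. For such $f$, the maximal functions in Sections 2–6 are suprema of continuous functions, so their superlevel sets are open. We write $\langle f\rangle_E$ for the average of $f$ over $E$.

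Let $1\le p<\infty$, and let $u,v\ge0$ be measurable with $u$ locally integrable. We write $(u,v)\in A_p^+$, with constant $A$, if
$$u(U)\Big(h^{-D}\int_Vf\Big)^p\le A\int_Vf^pv\qquad\text{for all }f\ge0\tag{2.1}$$
whenever $U=B^-(z,h)$ and $V=B^+(z,h)$. For $u=v=w$ and $p>1$, duality shows that (2.1) is the usual condition
$$w(U)\,\sigma(V)^{p-1}\le Ah^{Dp}.\tag{2.2}$$
In particular, $\sigma$ is then locally integrable. The weak type inequality implies (2.1), because $M^+(f1_V)\ge(2h)^{-D}\int_Vf$ on $U$.

We will repeatedly use that **(2.1) and (2.2) extend to all $U\preceq V$ with $\operatorname{diam}(U\cup V)\le h$.** Indeed, such sets lie in $B^-(z,h)$ and $B^+(z,h)$ for a suitable $z$. In the orthant case, let $z$ be the coordinatewise supremum of $U$. In the parabolic case, take the spatial coordinate of any point of $U$ and the supremum of the times in $U$.

The next two lemmas are variants of the disjointification arguments in [10, 3]. The selection is the one that turns Carleson families into sparse families, as in [7].

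**Lemma 4.** *Let $f$ be locally integrable, and let $V_1,\dots,V_N$ be bounded measurable sets with $\int_{V_i}f\ge m_i>0$. Suppose that*
$$\sum_{j\le i,\ V_j\cap V_i\ne\emptyset}m_j\le Km_i\qquad\text{for every } i.$$
*Then there are disjoint sets $F_i\subset V_i$ with $\int_{F_i}f=m_i/K$.*

*Proof.* Choose the sets in order. The sets $F_j$ with $j<i$ remove at most $(Km_i-m_i)/K$ from $\int_{V_i}f$. At least $m_i/K$ remains, and the measure $f\,dx$ has no atoms. ∎

**Lemma 5.** *Let $1\le p<\infty$, and let $P_r\subset B(0,Hr)$, $r>0$, be measurable sets. Suppose that*
$$u(B(x,r))\Big(r^{-D}\int_{x+P_r}f\Big)^p\le A\int_{x+P_r}f^pv$$
*for all $x$, $r$ and $f$. Then $\mathcal Nf(x)=\sup_r r^{-D}\int_{x+P_r}f$ satisfies*
$$u\{\mathcal Nf>\lambda\}\le C_{D,H,p}\,A\,\lambda^{-p}\int f^pv .$$

*Proof.* Take a compact subset of $\{\mathcal Nf>\lambda\}$. By Vitali's lemma it is covered by finitely many balls $B(x_i,r_i)$ with two properties: the balls $B(x_i,r_i/3)$ are disjoint, and $V_i=x_i+P_{r_i}$ satisfies $\int_{V_i}f>m_i:=\lambda r_i^D$. Order them by increasing radius.

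If $j\le i$ and $V_j$ meets $V_i$, then $B(x_j,r_j/3)\subset B(x_i,(2H+1)r_i)$. Hence Lemma 4 applies with $K=(6H+3)^D$. The hypothesis, applied to $f1_{F_i}$, gives
$$u(B(x_i,r_i))\le A(K/\lambda)^p\int_{F_i}f^pv.$$
Sum over $i$. ∎

## 3. Proof of Theorem 2

For $k\in\{1,2,\dots\}^d$, let $T_k=\operatorname{diag}(2^{-k_1},\dots,2^{-k_d})$ and $\Delta_k=\det T_k$. Put $P_h=[h,2h]^d$. The boxes $T_kP_h$ cover $[0,h]^d$ up to a null set. Therefore
$$M^+f\le\sum_kM_kf,\qquad M_kf(x)=\sup_{h>0}h^{-d}\int_{x+T_kP_h}f .$$
With $\mathcal N$ as in Lemma 5, we have $(M_kf)\circ T_k=\Delta_k\,\mathcal N(f\circ T_k)$.

Now $T_kB(x,h)\preceq T_k(x+P_h)$, and the union of these sets has diameter at most $3h$. By (2.1) and a change of variables, the pair $(u\circ T_k,v\circ T_k)$ satisfies the hypothesis of Lemma 5 with constant $3^{dp}\Delta_k^{-p}A$. Thus
$$u\{M_kf>\lambda\}\le CA\lambda^{-p}\int f^pv,$$
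with $C$ independent of $k$.

We also have $M_kf\le\Delta_k\|f\|_\infty$. Hence $\{M_kf>2\lambda\}\subset\{M_k(f1_{\{f>\lambda/\Delta_k\}})>\lambda\}$, and
$$\int(M_kf)^qu\le CA\int_0^\infty\lambda^{q-p-1}\int_{\{f>\lambda/\Delta_k\}}f^pv\ d\lambda=\frac{CA}{q-p}\,\Delta_k^{q-p}\int f^qv .$$
Since $\sum_k\Delta_k^{1-p/q}<\infty$, the first assertion follows.

If $y\in B^+(z,h)$, then $B^-(z,h)\subset B^-(y,2h)$. Therefore $(u,M^-u)\in A_1^+$ with constant $2^d$, which gives the second assertion. ∎

## 4. Operators with a lag

In Sections 4 and 5 we work in either geometry, with $1<p<\infty$ and $w\in A_p^+$. Constants may depend on the geometry, on $p$ and on the $A_p^+$ constant. Results like the two lemmas below are known from [8, 1, 5]. We prove them in the form we need.

We use the Whitney covering in a doubling metric space. A bounded open set $\Omega$ is the union of balls $B_i=B(z_i,r_i)$ with $\operatorname{dist}(z_i,\Omega^c)=20r_i$, such that the balls $10B_i\subset\Omega$ have bounded overlap.

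**Lemma 6.** *There are $\delta\in(0,1)$ and $s>1$ such that, for all balls $B$ and measurable $E\subset B$,*
$$w(E)\le C\Big(\frac{|E|}{|B|}\Big)^\delta w(2B),\qquad\langle\sigma^s\rangle_B^{1/s}\le C\langle\sigma\rangle_{2B}.$$

*Proof.* Let $E$ be a bounded set of positive measure. Let $E^*$ be the union of the open balls in which $E$ has density greater than $21^{-D}/2$. Then $E\subset E^*$ up to a null set, and $|E^*|\le C_1|E|$ with $C_1\ge2$. Moreover, $E^*$ lies within distance $C|E|^{1/D}$ of $E$.

Let $B_i$ be the Whitney balls of $E^*$. The interior of $21B_i$ is not contained in $E^*$, so $|E\cap21B_i|\le|B_i|/2$. Thus the set
$$V_i=B(z_i+\mathbf e_{4r_i},r_i)\setminus E\subset5B_i$$
has measure at least $|B_i|/2$, and $B_i\preceq V_i$. Taking $f=1$ in (2.1) gives $w(B_i)\le Cw(V_i)$. Summing, we get $w(E^*)\le Cw(E^*\setminus E)$. Hence $w(E)\le\theta w(E^*)$ for a fixed $\theta<1$.

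Now let $E_0=E\subset B$ and $E_{j+1}=E_j^*$. Summing a geometric series shows that $E_k$ lies within distance $C(C_1^k|E|)^{1/D}$ of $B$. So $E_k\subset2B$, and $w(E)\le\theta^kw(2B)$, whenever $C_1^k|E|\le c|B|$. The largest such $k\ge0$ gives the first inequality. If there is no such $k$, that inequality is trivial.

The weight $\sigma(-x)$ belongs to $A_{p'}^+$, so the first inequality also holds for $\sigma$, after decreasing $\delta$. Applying it to $E=B\cap\{\sigma>\lambda\}$ gives
$$|E|/|B|\le(C\langle\sigma\rangle_{2B}/\lambda)^{1/(1-\delta)}.$$
Integration in $\lambda$ proves the second inequality for $1<s<1/(1-\delta)$. ∎

For $K\ge2$, define the lagged operator
$$N_Kf(x)=\sup_{h>0}h^{-D}\int_{\{\|y\|\le h,\ \rho(y)\ge h/K\}}f(x+y)\,dy.$$

**Lemma 7.** *Each $N_K$ is bounded on $L^p(w)$.*

*Proof.* Let $P_r=\{\|y\|\le4Kr,\ \rho(y)\ge4r\}$, and define $q\in(1,p)$ by $q-1=(p-1)/s$. Cover $x+P_r$ by at most $C_K$ balls $B'$ of radius $r$ with centers in $x+P_r$. Since $\rho$ is 1-Lipschitz, $B(x,r)\preceq2B'$. Lemma 6 and (2.2) give
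$$\langle w\rangle_{B(x,r)}\langle w^{1-q'}\rangle_{B'}^{q-1}\le C\langle w\rangle_{B(x,r)}\langle\sigma\rangle_{2B'}^{p-1}\le C_K .$$
By Hölder's inequality, Lemma 5 applies with exponent $q$ and $u=v=w$. So $N_K$ is of weak type $(q,q)$ with respect to $w$. Interpolate with $L^\infty$. ∎

## 5. Reduction to a single layer

Call a number *dyadic* if it belongs to $2^{\mathbb Z}$. For dyadic $a$, define
$$L(a,h)=\{y:\ a\le\rho(y)<2a,\ \|y\|\le h\},$$
$$S_af(x)=\sup_{h>0}h^{-D}\int_{L(a,h)}f(x+y)\,dy,\qquad Sf=\sup_aS_af.$$
The set $L(a,h)$ is empty when $h<a$. In $S_a$ the lag $a$ stays fixed while the scale $h$ varies.

**Theorem 8.** *Let $w\in A_p^+$, and let $Y$ be $L^p(w)$ or $L^{p,\infty}(w)$. Then*
$$\|M^+\|_{L^p(w)\to Y}\le C\Big(1+\sup_a\|S_a\|_{L^p(w)\to Y}\Big).$$

The proof has two steps. The first replaces the sum over layers by a supremum. It is a good-$\lambda$ argument in the spirit of Muckenhoupt and Wheeden [9], based here on gaps along lines parallel to $\mathbf e$.

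**Proposition 9.** *If $f$ is bounded with compact support, then $\|M^+f\|_Y\le C\|Sf\|_Y$.*

*Proof.* For $t>0$ put
$$\phi(x,t)=\sup_{h>0}h^{-D}\int_{\{\|y\|\le h,\ \rho(y)\ge t\}}f(x+y)\,dy .$$
This is nonincreasing in $t$, and $\phi(x,a)\le\phi(x,2a)+Sf(x)$ for dyadic $a$. Let $\Lambda=2^{2D+1}$ and $K=2^m$, where $m\ge1$ will be chosen later. For $\lambda>0$ set
$$\Omega=\{M^+f>\lambda\},\qquad E=\{M^+f>\Lambda\lambda,\ Sf\le K^{-D}\lambda\}.$$
The set $\Omega$ is open and bounded. Fix one of its Whitney balls $B=B(z,r)$, and let $G=E\cap B$. We claim that
$$|G|\le CK^{-1}|B|.\tag{5.1}$$

*An upper bound on $G$.* Choose a dyadic $R\in[22r,44r)$ and a point $x_0\notin\Omega$ with $\|x_0-z\|=20r$. If $x\in B$, $\rho(y)\ge R$ and $\|y\|\le h$, then $x+y\in B^+(x_0,2h)$. Hence $\phi(x,R)\le2^D\lambda$ on $B$. It follows that
$$\phi(x,R/K)\le2^D\lambda+mK^{-D}\lambda\le2^{D+1}\lambda\qquad(x\in G).\tag{5.2}$$

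*A gap behind each point of $G$.* Let $x\in G$, and choose $h$ with $\int_{B^+(x,h)}f>\Lambda\lambda h^D$. For $t>0$ put $x'=x-\mathbf e_t$. Then
$$B^+(x,h)-x'\subset\{y:\ \rho(y)\ge t,\ \|y\|\le t+h\}.\tag{5.3}$$

* If $R/K\le t\le h$, then (5.3) gives $\phi(x',R/K)>2^{-D}\Lambda\lambda=2^{D+1}\lambda$. By (5.2), $x'\notin G$.
* If $h\le t\le Kh$, the set in (5.3) lies in $L(a,2t)\cup L(2a,2t)$, where $a$ is dyadic and $a\le t<2a$. Hence $2Sf(x')>(2K)^{-D}\Lambda\lambda\ge2K^{-D}\lambda$. Again $x'\notin G$.

With $b=\min\{h,R/K\}$, the two cases together show that
$$x-\mathbf e_t\notin G\qquad\text{for }b\le t\le Kb.\tag{5.4}$$

*Proof of (5.1).* Fix a line $\{\bar x+\tau\mathbf e:\tau\in\mathbb R\}$, and let $G'$ be the set of parameters $\tau$ corresponding to points of $G$. It lies in an interval of length $2R^\kappa$. By (5.4), each $\tau\in G'$ belongs to an interval $(\tau-Kb^\kappa,\tau+b^\kappa)$ in which $G'$ has density at most $2/K$. Here $Kb^\kappa\le R^\kappa$.

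Any compact subset of $G'$ is covered by finitely many of these intervals with overlap at most two. Their union has measure at most $4R^\kappa$. Thus $|G'|\le16R^\kappa/K$. The lines that meet $B$ cross the hyperplane $\{x_d=0\}$ in a set of $(d-1)$-dimensional measure at most $Cr^{d-1}$. Fubini's theorem now gives (5.1).

*Conclusion.* By (5.1), Lemma 6 and the bounded overlap of the Whitney balls, $w(E)\le CK^{-\delta}w(\Omega)$. Fix $K$ so that $CK^{-\delta}\le\Lambda^{-p}/2$. Put
$$\mu(\lambda)=\lambda^pw\{M^+f>\lambda\},\qquad\nu(\lambda)=\lambda^pw\{Sf>\lambda\}.$$
We have proved that
$$\mu(\Lambda\lambda)\le\tfrac12\mu(\lambda)+C\nu(K^{-D}\lambda).\tag{5.5}$$

The function $\mu$ is bounded. To see this, choose $z_0,h_0$ with $\operatorname{supp}f\subset B^-(z_0,h_0)$. Then $\{M^+f>\lambda\}\subset B^-(z_0,H)$, where $H=h_0+(\|f\|_1/\lambda)^{1/D}$. By (2.2),
$$w(B^-(z_0,H))\le AH^{Dp}\,\sigma(B^+(z_0,h_0))^{1-p}.$$
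This bounds $\mu(\lambda)$ for $\lambda\le\|f\|_\infty$, and $\mu$ vanishes for larger $\lambda$.

We may therefore iterate (5.5) to obtain
$$\mu(\lambda)\le C\sum_{k\ge1}2^{-k}\nu(K^{-D}\Lambda^{-k}\lambda).$$
For $Y=L^{p,\infty}(w)$, take the supremum in $\lambda$. For $Y=L^p(w)$, integrate against $d\lambda/\lambda$. ∎

The second step lets different layers act on different functions, whose sum is controlled by a lagged operator. It involves no weights.

**Proposition 10.** *There are $K$ and $C$, depending only on the geometry, with the following property. For each bounded $f$ there are functions $g_a\ge0$, indexed by dyadic $a$, such that pointwise*
$$\sum_ag_a\le CN_Kf,\qquad Sf\le CN_Kf+C\sup_a\big(S_{a/2}\,g_a+S_a\,g_a\big).$$

*Proof.* Let $Z_a=\{z:\rho(z)\ge a/4,\ \|z\|\le a/2\}$. Its measure is $ca^D$ with $c>0$. Put $\mathcal A_af(x)=\langle f\rangle_{x+Z_a}$, so that $\mathcal A_af\le CN_2f$. Let $K=2^m\ge4$, and define
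$$g_a=\mathcal A_af\cdot1_{\{\mathcal A_af>2\sup_{s\ge Ka}\mathcal A_sf\}}.$$
Here and below $s$ is dyadic.

If $g_a(x)>0$ and $s\ge Ka$, then $g_s(x)<g_a(x)/2$. So the nonzero values $g_a(x)$ decrease geometrically within each residue class of $\log_2a$ modulo $m$. This gives
$$\sum_ag_a\le2m\sup_a\mathcal A_af\le Cm\,N_Kf.$$
The definition also gives
$$\mathcal A_af\le g_a+2\sup_{s\ge Ka}\mathcal A_sf.\tag{5.6}$$

Fix $x$, $a$ and $h$. If $h\le Ka$, then $h^{-D}\int_{x+L(a,h)}f\le N_Kf(x)$. Suppose that $h>Ka$, and put
$$L'=L(a/2,2h)\cup L(a,2h).$$
Since $L(a,h)-Z_a\subset L'$, Fubini's theorem and (5.6) give
$$\int_{x+L(a,h)}f\le\int_{x+L'}\mathcal A_af\le(2h)^D(S_{a/2}g_a+S_ag_a)(x)+2\int_{x+L'}\sup_{s\ge Ka}\mathcal A_sf.\tag{5.7}$$

We estimate the last term using two facts. First, $L'$ is thin: for every ball $B$ of radius $r\ge a$,
$$|L'\cap B|\le C(a/r)\,r^D.\tag{5.8}$$
Second, if $s\ge4a$, then $L'+Z_s\subset\{s/4\le\rho(y)<s,\ \|y\|\le2h+s\}$. The latter set consists of two layers, so
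$$\int_{x+L'+Z_s}f\le2(2h+s)^DSf(x).\tag{5.9}$$

For $Ka\le s\le h$, these facts yield
$$\int_{x+L'}\mathcal A_sf=\frac1{|Z_s|}\int_{L'+Z_s}f(x+z)\,|L'\cap(z-Z_s)|\,dz\le C\,\frac as\,h^DSf(x).$$
The sum over these $s$ is at most $CK^{-1}h^DSf(x)$.

For $s>h$, (5.9) gives $\mathcal A_sf\le CSf(x)$ at every point of $x+L'$. Also, $|L'|\le CK^{-1}h^D$ by (5.8). Hence the last term of (5.7) is at most $CK^{-1}h^DSf(x)$.

Taking the supremum over $a$ and $h$, we obtain
$$Sf\le N_Kf+2^D\sup_a(S_{a/2}g_a+S_ag_a)+CK^{-1}Sf,$$
with $C$ independent of $K$. Since $Sf\le\|f\|_\infty$, the last term can be absorbed when $K$ is large. ∎

*Proof of Theorem 8.* For both choices of $Y$ we have $\|\sup_aF_a\|_Y^p\le\sum_a\|F_a\|_Y^p$. Let $\mathfrak S=\sup_a\|S_a\|_{L^p(w)\to Y}$. Propositions 9 and 10 give
$$\|M^+f\|_Y^p\le C\|N_Kf\|_{L^p(w)}^p+C\mathfrak S^p\sum_a\|g_a\|_{L^p(w)}^p\le C(1+\mathfrak S^p)\|N_Kf\|_{L^p(w)}^p.$$
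Lemma 7 completes the proof. ∎

## 6. Dimension three: proof of Theorem 1(a)

Necessity was noted in Section 2. Let $w\in A_p^+$ on $\mathbb R^3$. By Theorem 8, it suffices to prove the weak type inequality for $S_a$, uniformly in $a$.

Fix $a$. For dyadic $\ell\ge a$, put
$$\Pi_\ell=[a,2a]\times[0,2\ell]\times[\ell,2\ell],\qquad Tf(x)=\sup_{\ell\ge a}\ell^{-3}\int_{x+\Pi_\ell}f.$$
A point $y\in L(a,h)$ with $y_1\le y_2\le y_3$ lies in $\Pi_\ell$ for some dyadic $\ell\in[a,h]$. Since $\sum_{\ell\le h}\ell^3\le2h^3$, the operator $S_a$ is at most twice the sum of the six versions of $T$ obtained by permuting coordinates. The class $A_p^+$ is invariant under permutations, so it suffices to treat $T$.

Fix $\lambda>0$. A *block of size $\ell$* is a product $Q=I_1\times I_2\times I_3$ of dyadic intervals of lengths $a,\ell,\ell$. For such a block, put
$$U_Q=\Big\{x\in Q:\int_{x+\Pi_\ell}f>\lambda\ell^3\Big\}.$$
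These sets cover $\{Tf>\lambda\}$. When $U_Q\ne\emptyset$, let $\zeta=\sup\{x_2:x\in U_Q\}$ and
$$V_Q=(\overline{I_1}+[a,2a])\times[\zeta,\zeta+2\ell]\times(\overline{I_3}+[\ell,2\ell]).$$
Then $U_Q\preceq V_Q$ and $\operatorname{diam}(U_Q\cup V_Q)\le3\ell$. Some $x\in\overline{U_Q}$ has $x_2=\zeta$, and for this point $x+\Pi_\ell\subset V_Q$. By continuity,
$$\int_{V_Q}f\ge m_Q:=\lambda\ell^3 .$$

Take any finite family of blocks with $U_Q\neq\emptyset$, ordered by increasing size. Let $Q$ have size $\ell$, and let $\ell'\le\ell$. We count the blocks $Q'$ of size $\ell'$ with $V_{Q'}\cap V_Q\ne\emptyset$. There are at most five choices for the first interval of $Q'$, since all first intervals have length $a$. There are at most $C\ell/\ell'$ choices for each of the other two. Therefore
$$\sum_{\substack{Q'\text{ of size}\le\ell\\ V_{Q'}\cap V_Q\ne\emptyset}}m_{Q'}\le C\lambda\sum_{\ell'\le\ell}(\ell/\ell')^2\,\ell'^{\,3}\le Cm_Q.$$

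Lemma 4 gives disjoint sets $F_Q\subset V_Q$ with $\int_{F_Q}f=c\lambda\ell^3$, where $c>0$ is an absolute constant. Applying (2.1) to $U_Q\preceq F_Q$, we get
$$\sum_Qw(U_Q)\le C\lambda^{-p}\sum_Q\int_{F_Q}f^pw\le C\lambda^{-p}\int f^pw .$$
The constant depends neither on the finite family nor on $a$. ∎

## 7. Proof of Theorem 3

If $M^+$ is bounded, then $w\in A_p^+$, so $\sigma$ is locally integrable. Testing on $\sigma1_{B^+}$ gives (1.2).

Conversely, assume (1.2). On $B^-(z,h)$ we have $M^+(\sigma1_{B^+(z,h)})\ge(2h)^{-D}\sigma(B^+(z,h))$, so $w\in A_p^+$. By Theorem 8, it suffices to bound $S_a$ on $L^p(w)$, uniformly in $a$. For a fixed layer we adapt the usual dyadic proof of Sawyer's testing theorem [12]. Write points as $(\xi,t)\in\mathbb R^n\times\mathbb R$, with $n=1$ in the planar case.

**Step 1: dyadic reduction.** In the plane, $L(a,h)$ is covered by three sets: $\{\rho(y)\ge a,\ \|y\|\le4a\}$, the strip $(4a,h]\times[a,2a]$, and the reflection of this strip in the diagonal. The first contributes at most $16N_4f$, which Lemma 7 controls. The other two are symmetric. So in both geometries it suffices to bound
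$$Tf(x)=\sup_{h\ge a}h^{-D}\int_{W_h\times[a^\kappa,(2a)^\kappa]}f(x+y)\,dy,$$
where $W_h=(4a,h]$ in the plane and $W_h=[-h/2,h/2]^n$ in the parabolic case.

Partition the $t$-axis into intervals $I=[\tau-a^\kappa,\tau)$, and put $I^*=[\tau,\tau+(2a)^\kappa]$. The intervals $I^*$ have bounded overlap. It is therefore enough to fix $I$ and show that
$$\int_{\mathbb R^n\times I}(Tf)^pw\le C\int_{\mathbb R^n\times I^*}f^pw.\tag{7.1}$$

Let $J\subset\mathbb R^n$ be a cube of side $\ell_J$ in a dyadic grid $\mathcal D$. In the parabolic case put $J^\flat=J$. In the planar case let $J^\flat$ be the left neighbor of $J$. On $\mathbb R^n\times I$, the function $Tf$ is bounded by a constant times a finite sum of functions
$$T_{\mathcal D}f(\xi,t)=\sup\Big\{\ell_J^{-D}\int_{J\times I^*}f:\ J\in\mathcal D,\ \ell_J\ge2a,\ \xi\in J^\flat\Big\}.$$
In the parabolic case this holds because $\xi+W_{2h}$ lies in a cube of comparable size from one of the $3^n$ standard shifted grids.

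In the plane we use the usual grid. Suppose that $4a<\eta-\xi\le h$. Let $\ell$ be the least length at which the dyadic intervals containing $\xi$ and $\eta$ are equal or adjacent. By minimality they are distinct, and $\ell/2<\eta-\xi<2\ell$. Thus $\eta\in J$ for an interval $J$ with $\xi\in J^\flat$ and $2a<\ell_J<2h$. There is one such $J$ for each length, and summing a geometric series gives the bound.

**Step 2: a Carleson condition.** Restrict the supremum in $T_{\mathcal D}$ to a finite family of cubes. Partition the set where it is positive into sets $E_J\subset J^\flat\times I$ on which it is attained at $J$. Define a measure on $\mathbb R^n$ by $\mu(F)=\sigma(F\times I^*)$, and put $\alpha_J=w(E_J)(\mu(J)/\ell_J^D)^p$. Then
$$\int_{\mathbb R^n\times I}(T_{\mathcal D}f)^pw=\sum_J\alpha_J\Big(\frac1{\mu(J)}\int_Jg\,d\mu\Big)^p,\qquad g(\xi)=\frac{\int_{I^*}f(\xi,t)\,dt}{\int_{I^*}\sigma(\xi,t)\,dt}.$$
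Hölder's inequality gives $\int g^pd\mu\le\int_{\mathbb R^n\times I^*}f^pw$. By the dyadic Carleson embedding theorem, (7.1) follows once we show that
$$\sum_{J\subset J_0}\alpha_J\le C\mu(J_0)\qquad(J_0\in\mathcal D).\tag{7.2}$$

**Step 3: proof of (7.2).** Put $\widehat J=J\times[\tau,\tau+\ell_J^\kappa]$. Up to a null set, $\widehat J=B^+(z_J,\ell_J)$ for a point $z_J$. Since $\ell_J\ge2a$,
$$J\times I^*\subset\widehat J,\qquad J^\flat\times I\subset B^-(z_J,\ell_J).$$
If $J\subset Q$ are cubes of the family, then $\widehat J\subset\widehat Q$ and $E_J\subset B(z_Q,\ell_Q)$.

For $k\ge0$, let $\mathcal F_k$ consist of the cubes $J\subset J_0$ of the family with
$$2^k\le\sigma(\widehat J)/\mu(J)<2^{k+1}.$$
Let $Q$ be a maximal cube of $\mathcal F_k$. If $J\in\mathcal F_k$ and $J\subset Q$, then on $E_J$
$$M^+(\sigma1_{\widehat Q})\ge(2\ell_J)^{-D}\sigma(\widehat J)\ge2^{k-D}\mu(J)/\ell_J^D.$$
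The sets $E_J$ are disjoint, so (1.2) gives
$$\sum_{J\in\mathcal F_k,\ J\subset Q}\alpha_J\le C2^{-kp}\sigma(\widehat Q)\le C2^{-k(p-1)}\mu(Q).$$
Sum over the disjoint maximal cubes $Q$, and then over $k$. This proves (7.2). ∎

## 8. The counterexamples

In both examples $\log w$ is Lipschitz in the Euclidean sense. Hence (2.2) is immediate for $h\le1$, and we only consider $h\ge1$. We also use the identity
$$\Big(\int_{-\infty}^{t_0}e^t\,dt\Big)\Big(\int_{t_0}^\infty e^{-t/(p-1)}\,dt\Big)^{p-1}=(p-1)^{p-1}.\tag{8.1}$$

### 8.1. Proof of Theorem 1(c)

In either geometry, write $x=(\xi,t)\in\mathbb R^n\times\mathbb R$ with $n=d-1\ge1$. Let
$$w(\xi,t)=e^t\,v(\xi),\qquad v(\xi)=(1+|\xi|_\infty)^{Dp-n}.$$
Let $z=(\xi_0,t_0)$ and $Q=\{|\xi-\xi_0|_\infty\le h\}$. By (8.1),
$$w(B^-(z,h))\,\sigma(B^+(z,h))^{p-1}\le C\Big(\int_Qv\Big)\Big(\int_Qv^{1-p'}\Big)^{p-1}.$$
If $|\xi_0|_\infty\ge2h$, then $v$ is comparable to a constant on $Q$, and the right side is at most $Ch^{np}\le Ch^{Dp}$. Otherwise $\int_Qv\le Ch^{Dp}$, while $v^{1-p'}$ is integrable on $\mathbb R^n$ because $(Dp-n)/(p-1)>n$. Thus $w\in A_p^+$.

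Let $f=1_{[0,1]^d}$. For $\xi\in(-\infty,0]^n$ and $-1\le t\le0$, the set $B^+((\xi,t),2+2|\xi|_\infty)$ contains $[0,1]^d$. Hence
$$\int(M^+f)^pw\ge c\int_{(-\infty,0]^n}(1+|\xi|_\infty)^{-n}\,d\xi=\infty .$$
Finally, for $h\ge1$ we have $w(B^-(0,h))\ge ch^{Dp}$ and $\int_{B^+(0,h)}w^{1-r'}\ge c_r>0$. So $w\notin A_r^+$ for $1<r<p$. ∎

**Remark.** For $\kappa>1$, the parabolic failure occurs among positive supersolutions of (1.1). Let $\beta=Dp-n$ and
$$u(\xi,t)=e^{ct}(1+|\xi|^{\kappa'})^{\beta/\kappa'},$$
where $|\xi|$ is the Euclidean norm. The proof above applies to $u$ for every $c>0$. The function $\varphi=\log u$ has bounded spatial gradient, and the field
$$|\nabla\varphi|^{\kappa-2}\nabla\varphi=\beta^{\kappa-1}\xi\,(1+|\xi|^{\kappa'})^{1-\kappa}$$
has bounded divergence. Hence $\operatorname{div}(|\nabla u|^{\kappa-2}\nabla u)\le Cu^{\kappa-1}$, with $C$ independent of $c$. So $u$ is a supersolution when $c$ is large.

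### 8.2. Proof of Theorem 1(b)

Let $d\ge4$. Like the two-weight example in [14], our example places mass along an antidiagonal. Here the divergence comes from many scales of $M^+$ using the same mass.

Put $m(s,t)=1+|s|+|t|$, and define the increasing function
$$\psi(s)=\begin{cases}(1+|s|)^{-p-1},&s\le0,\\ e^s,&s\ge0.\end{cases}$$
The weight is
$$w(x)=e^{x_4+\dots+x_d}\,v(x_1+x_2,x_3),\qquad v(s,t)=m(s,t)^{dp-1}\psi(s).$$

**The weight belongs to $A_p^+$.** Fix $z$ and $h\ge1$, and put $s_0=z_1+z_2$ and $t_0=z_3$. By (8.1), it suffices to show that $I_-I_+^{p-1}\le Ch^{dp}$, where
$$I_-=\int_{[0,h]^3}v(s_0-y_1-y_2,\ t_0-y_3)\,dy,\qquad I_+=\int_{[0,h]^3}v(s_0+y_1+y_2,\ t_0+y_3)^{1-p'}dy.$$

If $m(s_0,t_0)\ge6h$, then $m$ is comparable to $m(s_0,t_0)$ in both integrals. Since $\psi$ is increasing, $I_-I_+^{p-1}\le Ch^{3p}\le Ch^{dp}$.

Suppose that $m(s_0,t_0)<6h$. Then $m\le9h$ in both integrals. The image of Lebesgue measure on $[0,\infty)^2$ under $\tau=y_1+y_2$ is $\tau\,d\tau$. Therefore
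$$I_-\le Ch^{dp}\int_{-\infty}^{s_0}(s_0-s)\psi(s)\,ds\le Ch^{dp}\begin{cases}(1+|s_0|)^{1-p},&s_0\le0,\\ e^{s_0},&s_0\ge0.\end{cases}$$
For $I_+$, we first integrate in $t$:
$$\omega(s):=\int_{\mathbb R}v(s,t)^{1-p'}dt=C\,\psi(s)^{-1/(p-1)}(1+|s|)^{-(d-1)p/(p-1)}.$$
For $s\ge0$, this is at most $Ce^{-s/(p-1)}$. For $s\le0$, it equals $C(1+|s|)^{-((d-2)p-1)/(p-1)}$, which is integrable because $d\ge4$. Hence
$$I_+\le\int_{s_0}^\infty(s-s_0)\,\omega(s)\,ds\le C\begin{cases}1+|s_0|,&s_0\le0,\\ e^{-s_0/(p-1)},&s_0\ge0.\end{cases}$$
The two estimates give $I_-I_+^{p-1}\le Ch^{dp}$.

**The weak type inequality fails.** Let $N\ge1$ be an integer, $H=2^{dN}$ and $\lambda=2^{-d(d-1)N}$. The set
$$F=\{y:\ |y_1|\le2H,\ \ 0\le y_1+y_2\le1,\ \ 0\le y_i\le1\text{ for }i\ge3\}$$
satisfies $w(F)\le CH$.

For each $h=2^j$ with $(d-1)N\le j\le dN$, put $b=\lambda h^d$. Then $1\le b\le h\le H$. Define
$$E_h=\{x:\ |x_1|\le H,\ \ -2b<x_1+x_2<-b,\ \ -2h<x_3<-h,\ \ -1<x_i<0\text{ for }i\ge4\}.$$
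These $N+1$ sets are disjoint, and
$$w(E_h)\ge c\,Hbh\cdot h^{dp-1}b^{-p-1}=cH\lambda^{-p}.$$

Let $x\in E_h$. The set $F\cap\{x_1\le y_1\le x_1+b\}$ has measure $b$. Its points satisfy
$$y_2-x_2=(y_1+y_2)-(x_1+x_2)-(y_1-x_1)\in[0,1+2b],$$
so it is contained in $x+[0,3h]^d$. Thus $M^+1_F(x)\ge b/(3h)^d=3^{-d}\lambda$. Summing over $h$ gives
$$\lambda^p\,w\{M^+1_F\ge3^{-d}\lambda\}\ge cN\,w(F),$$
with $c>0$ independent of $N$. Letting $N\to\infty$ completes the proof. ∎
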